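\documentclass[10pt]{amsart}
\usepackage{amssymb,geometry}
\usepackage[T1]{fontenc}
\newcommand{\la}{\lambda}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\arccosh}{arccosh}
\DeclareMathOperator{\dist}{dist}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{mainthm}{Theorem}

\title[Distinct parts of $\beta$-Plancherel random partitions]{Distinct parts of $\beta$-Plancherel random partitions: laws of large numbers and the Vershik--Kerov constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The $\beta$-Plancherel measure weights a partition of $n$ by the $\beta$-th power of its dimension. Han and Xiong bounded the expected number of distinct parts by $(\frac4\pi+o(1))\sqrt n$. They conjectured that it is asymptotic to $c(\beta)\sqrt n$, where $c(\beta)$ increases from $\frac8{\pi^2}$ to $\frac4\pi$. We prove that $c(\beta)$ exists for every $\beta>0$, is continuous, and has these two values as its limits and as its optimal bounds; monotonicity is obtained only in part. More generally, we prove a law of large numbers for every hook length and every local pattern. We also prove Vershik's prediction that the normalized logarithm of the dimension converges for every $\beta>0$. Finally, we show that the largest dimension is $\sqrt{n!}\,e^{-(\mathfrak d+o(1))\sqrt n}$ with $\mathfrak d=0.70034\ldots$ given by an explicit series.
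\end{abstract}
\maketitle

\section{Introduction}
Measures on partitions built from the representations of the symmetric group link combinatorics with probability and statistical mechanics. Their macroscopic behavior is described by the limit shape theorem of Logan--Shepp and Vershik--Kerov \cite{LS,VK77}. Statistics that depend on the fine structure of the boundary of the Young diagram are harder to reach, and they have mostly been treated in exactly solvable cases.

This paper determines the leading order of such statistics for all the $\beta$-Plancherel measures. Let $f_\la$ be the number of standard Young tableaux of shape $\la$. For $0\le\beta<\infty$ and $|\la|=n$, put
$$
\PP_n^{(\beta)}(\la)=\frac{(f_\la)^\beta}{\sum_{|\nu|=n}(f_\nu)^\beta},
$$
and let $\PP_n^{(\infty)}$ be uniform on the partitions of $n$ that maximize $f_\la$. We write $\la_{(n)}^{(\beta)}$ for a partition with law $\PP_n^{(\beta)}$, and $d_h(\la)$ for the number of boxes of $\la$ with hook length $h$. Thus $d(\la):=d_1(\la)$ is the number of distinct parts.

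\subsection{The number of distinct parts.}
The relation $\E[d(\la_{(n)}^{(\beta)})]\sim c(\beta)\sqrt n$ is known for three values of $\beta$ (see \cite{HX} and the references there):
$$
c(0)=\frac{\sqrt6}\pi,\qquad c(1)=1,\qquad c(2)=\frac{32}{3\pi^2}.
$$
For $\beta=2$, Bufetov \cite[Lemma~2.1]{Bu} proved that $d_h/\sqrt n\to\frac{32h^2}{(4h^2-1)\pi^2}$ in probability, and Han and Xiong \cite{HX} expanded $\E[d_h]$ to all orders. For general $\beta>0$ they proved the bound \cite[Theorem~4]{HX}
\begin{equation}\label{eq:HX}
\limsup_{n\to\infty}\E[d(\la_{(n)}^{(\beta)})]/\sqrt n\le\frac4\pi .
\end{equation}
From a heuristic description of the local configuration, they conjectured that $c(\beta)$ exists and is non-decreasing \cite[Conjecture~7.2]{HX}, and that it tends to $\frac8{\pi^2}$ as $\beta\to0^+$ and to $\frac4\pi$ as $\beta\to\infty$ \cite[Conjecture~7.3]{HX}.

\subsection{The dimension of a random partition.}
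Vershik and Kerov \cite{VK85} showed that $-n^{-1/2}\log(f_\la/\sqrt{n!})$ stays between two positive constants, both for a typical Plancherel partition and for a partition of maximal dimension. Convergence was proved for $\beta=2$ by Bufetov \cite{Bu}, and recently for $\beta=\infty$ by Aggarwal and Elboim \cite{AE}. The latter obtain
\begin{equation}\label{eq:AE}
\max_{|\la|=n}f_\la=\sqrt{n!}\;e^{-(\mathfrak d+o(1))\sqrt n}
\end{equation}
with an error term, but without a formula for $\mathfrak d$. Vershik \cite{Ve} predicted convergence for every $\beta>0$, and this is left open in \cite{AE}.

\subsection{Main results.}
We say that a statistic $W_n$ \emph{converges exponentially} to a constant $W$ if $\E[W_n]\to W$ and if, for every $\eps>0$, there is $\kappa>0$ with $\PP_n^{(\beta)}(|W_n-W|>\eps)\le e^{-\kappa\sqrt n}$ for large $n$.

\begin{mainthm}[Distinct parts]\label{mth:d}
For every $\beta\in(0,\infty]$, the ratio $d(\la_{(n)}^{(\beta)})/\sqrt n$ converges exponentially to a constant $c(\beta)$. The function $c$ is continuous on $(0,\infty]$, and
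$$
\lim_{\beta\to0^+}c(\beta)=\frac8{\pi^2},\qquad\lim_{\beta\to\infty}c(\beta)=c(\infty)=\frac4\pi .
$$
Moreover,
\begin{equation}\label{eq:ineq}
\frac8{\pi^2}\le c(\beta)\le1\le c(\beta')\le\frac4\pi\qquad(0<\beta\le1\le\beta'\le\infty).
\end{equation}
\end{mainthm}

This replaces \eqref{eq:HX} by an asymptotic equality. It proves Conjecture~7.3 of \cite{HX} and the existence statement of Conjecture~7.2. By \eqref{eq:ineq}, the conjectured inequality $c(\beta_1)\le c(\beta_2)$ holds whenever $[\beta_1,\beta_2]$ contains $0$, $1$ or $\infty$. We do not prove it for the other pairs.

\begin{mainthm}[Every hook length]\label{mth:h}
For every $h\ge1$ and $\beta\in(0,\infty]$, the ratio $d_h(\la_{(n)}^{(\beta)})/\sqrt n$ converges exponentially to a constant $c_h(\beta)$, which is continuous in $\beta\in(0,\infty]$. With $t_0=0$ and $t_k=k\cot\frac\pi{2k}$,
$$
\lim_{\beta\to0^+}c_h(\beta)=\frac8{\pi^2},\qquad c_h(\infty)=\frac2\pi\,(t_{h+1}-2t_h+t_{h-1}).
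$$
\end{mainthm}

Theorems~\ref{mth:d} and~\ref{mth:h} are proved in Sections~\ref{ssec:lln} and~\ref{sec:constants}. Throughout the paper we use the positive weights
$$
a_1=\log\pi,\qquad a_k=\log\frac{k^2}{k^2-1}\quad(k\ge2).
$$

\begin{mainthm}[Dimensions]\label{mth:dim}
\textup{(a)} For every $\beta\in(0,\infty]$, the statistic $-n^{-1/2}\log(f_\la/\sqrt{n!})$ converges exponentially under $\PP_n^{(\beta)}$ to a constant $\mathfrak d(\beta)$.

\textup{(b)} The constant in \eqref{eq:AE} is
$$
\mathfrak d=\mathfrak d(\infty)=\sum_{k\ge1}a_k\Bigl(\frac{4k^2}{\pi^2}-\frac{2k}\pi\cot\frac\pi{2k}\Bigr)=0.70034\ldots
$$
\end{mainthm}

Part (a) is proved in Section~\ref{ssec:lln} and part (b) in Section~\ref{ssec:infty}.

These results come from a description of the local structure of $\la_{(n)}^{(\beta)}$. Let $X=\{0,1\}^{\Z}$, let $\tau$ be the shift, $(\tau\eta)_x=\eta_{x+1}$, and let $\cM$ be the compact set of stationary probability measures on $X$. Encode $\la$ by $\eta=\eta(\la)\in X$, where $\eta_x=1$ if and only if $x\in\{\la_i-i:i\ge1\}$. The ones are called particles and the zeros holes. The limit shape corresponds to the particle density
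$$
\varrho(u)=\frac1\pi\arccos\frac u2\qquad(-2\le u\le2)
$$
near the position $u\sqrt n$. Put $N_k=\eta_0+\dots+\eta_{k-1}$. For $\rho\in[0,1]$ and $\mu\in\cM$, define
\begin{equation}\label{eq:I}
v_k=\E_\mu[(N_k-k\rho)^2],\qquad e_\rho(\mu)=\frac12\sum_{k\ge1}a_kv_k,\qquad I_{\beta,\rho}(\mu)=e_\rho(\mu)-\frac1\beta\,s(\mu),
\end{equation}
where $s(\mu)$ is the entropy per site. We call $e_\rho$ the energy.

\begin{mainthm}[Local structure]\label{mth:local}
Let $\beta\in(0,\infty]$.

\textup{(a)} If $\rho\in(0,1)$ is irrational, or if $\rho=p/q$ in lowest terms and $\beta<8q^2$, then $I_{\beta,\rho}$ has a unique minimizer $\mu_{\beta,\rho}$ in $\cM$.

\textup{(b)} For every continuous function $G$ on $[-2,2]\times X$, under $\PP_n^{(\beta)}$,
$$
\frac1{\sqrt n}\sum_{|x|\le2\sqrt n}G\Bigl(\frac x{\sqrt n},\tau^x\eta\Bigr)\quad\text{converges exponentially to}\quad\int_{-2}^2\int_XG(u,\eta)\,\mu_{\beta,\varrho(u)}(d\eta)\,du .
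$$
\end{mainthm}

Part (a) is proved in Section~\ref{sec:unique} and part (b) in Section~\ref{ssec:lln}. The constants of the first three theorems are $c=c_1$ and
\begin{equation}\label{eq:formulas}
c_h(\beta)=\int_{-2}^2\mu_{\beta,\varrho(u)}(\eta_0=0,\eta_h=1)\,du,\qquad
\mathfrak d(\beta)=\int_{-2}^2e_{\varrho(u)}(\mu_{\beta,\varrho(u)})\,du .
\end{equation}

For continuous log-gases, Lebl\'e and Serfaty \cite{LeS} reduced the local statistics to a variational problem for stationary processes. Erbar, Huesmann and Lebl\'e \cite{EHL} then proved by displacement convexity that its minimizer is unique in dimension one. We follow this plan, using the rounded midpoints of \cite{KL,GRST,Sl} in place of displacement interpolation.

On the lattice, convexity is not strict, and it only shows that two minimizers interlace. We exclude this possibility by switching at random between two height functions. Exchanges of height functions, and the special role of irrational slopes, appear in Sheffield's work on random surfaces \cite{Sh}. The comparison between the energy and the entropy of an interface goes back to Thouless \cite{Th}; see also \cite{SS}. In Section~\ref{ssec:upper} we adapt to positive temperature the construction of \cite{AE}, which selects a flat scale and concatenates blocks along the limit shape.

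\subsection{Organization.}
Section~\ref{sec:prelim} recalls the Vershik--Kerov formula and relates it to the energy $e_\rho$. Section~\ref{sec:unique} solves the uniqueness problem. Section~\ref{sec:global} passes from partitions to stationary processes, and Section~\ref{sec:constants} studies the constants. Section~\ref{sec:discussion} discusses what remains open.

\section{Preliminaries}\label{sec:prelim}
We write $L=\sqrt n$, $T=1/\beta\in[0,\infty)$, and $\Delta z_k=z_{k+1}-2z_k+z_{k-1}$.

\subsection{The Vershik--Kerov formula.}
A \emph{lattice path} is an integer-valued function on an interval of $\Z$ with increments in $\{0,1\}$, extended by linear interpolation. The path of a partition $\la$ is $y(x)=-\#\{i:\la_i-i\ge x\}$, and its increments are $y(x+1)-y(x)=\eta_x$. The paths obtained in this way are exactly those that equal $\min(x,0)$ for large $|x|$. Boxes with hook length $k$ correspond to the sites $x$ with $\eta_x=0$ and $\eta_{x+k}=1$.

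Extend $\varrho$ by $1$ to the left of $-2$ and by $0$ to the right of $2$, and put
$$
R(t)=-\int_t^\infty\varrho(r/L)\,dr,\qquad\phi=y-R .
$$
Then $R(t)=\min(t,0)$ for $|t|\ge2L$, the function $\phi$ is $1$-Lipschitz, and $|\la|=n-\int\phi$. For an interval $P$ let
$$
\|g\|_P^2=\iint_{P\times P}\Bigl(\frac{g(t)-g(t')}{t-t'}\Bigr)^2dt\,dt',\qquad\text{and let}\qquad\gamma_k=\sum_{l\ge1}\frac1{l(l+1)(2l+1)k^{2l}} .
$$

\begin{lem}[Vershik--Kerov \cite{VK85}]\label{lem:VK}
For every partition $\la$ of $n$ we have $f_\la=n!\,(e/n)^{n/2}e^{-\cH(\la)}$, where
\begin{equation}\label{eq:H}
\cH(\la)=\frac14\|\phi\|_{\mathbb R}^2+\frac12\sum_{k\ge1}\gamma_kd_k(\la)+\int_{|t|\ge2L}|\phi(t)|\arccosh\frac{|t|}{2L}\,dt .
\end{equation}
\end{lem}

This exact form is stated in \cite[Section~2]{AE}, in terms of the difference $-2\phi$ between the rotated profile and the limit shape. In particular, $\PP_n^{(\beta)}$ is proportional to $e^{-\beta\cH}$, and $-\log(f_\la/\sqrt{n!})=\cH(\la)+O(\log n)$.

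\subsection{Entropy and energy.}
Let $\Ent$ denote Shannon entropy, and let $\mathsf b(p)$ be the entropy of a Bernoulli$(p)$ variable. We use the following standard facts \cite{Ge,Wa}. For $\mu\in\cM$,
$$
s(\mu)=\inf_\ell\frac1\ell\Ent(\eta_0,\dots,\eta_{\ell-1})=\lim_{k\to\infty}\Ent(\eta_0\mid\eta_{-k},\dots,\eta_{-1})=\Ent(\eta_0\mid\eta_{<0}).
$$
The function $s$ is upper semicontinuous, and the entropy of a mixture of stationary measures is the integral of their entropies. If $\mu$ has density $\rho$, then $s(\mu)\le\mathsf b(\rho)$, with equality only for the product measure.

The energy is a sum of nonnegative terms that are continuous in $(\rho,\mu)$ and linear in $\mu$. Hence $I_{\beta,\rho}(\mu)$ is jointly lower semicontinuous, the minimum
$$
\Phi(\rho):=\min_{\mu\in\cM}I_{\beta,\rho}(\mu)
$$
is attained, and $\Phi$ is lower semicontinuous. It is bounded by Lemma~\ref{lem:sturm} below. Almost every ergodic component of a minimizer is a minimizer. Since $v_k\ge k^2(\E_\mu[\eta_0]-\rho)^2$, a measure of finite energy has density $\rho$.

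Put $v_0=0$ and $v_{-k}=v_k$. Then $\E_\mu[(\eta_0-\rho)(\eta_k-\rho)]=\frac12\Delta v_k$, so that
\begin{equation}\label{eq:pk}
p_k:=\mu(\eta_0=0,\eta_k=1)=\tfrac12\E_\mu[(\eta_k-\eta_0)^2]=v_1-\tfrac12\Delta v_k .
\end{equation}
The next lemma shows that $e_\rho$ is the value per site of the first two terms of \eqref{eq:H}. Let
$$
S(t)=\int_0^t(\eta_{\lfloor r\rfloor}-\rho)\,dr,\qquad V(r)=\int_0^1\E_\mu\bigl[(S(t+r)-S(t))^2\bigr]\,dt .
$$

\begin{lem}\label{lem:energy}
For every $\mu\in\cM$ and $\rho\in[0,1]$,
$$
\frac12\int_0^\infty\frac{V(r)}{r^2}\,dr+\frac12\sum_{k\ge1}\gamma_kp_k=e_\rho(\mu)\in[0,\infty].
$$
\end{lem}

\begin{proof}
Let $\Lambda(t)=\max(1-|t|,0)$ and $B=\Lambda*\Lambda$, so that $B''=\Delta\Lambda$ and $B(\pm1)=\frac16$. The function $V$ is even and vanishes at $0$, and $V''(r)=\sum_{k\in\Z}\Delta v_k\,\Lambda(r-k)$. Therefore, for $r\ge0$,
$$
V(r)=v_1\bigl(B(r-1)+B(r+1)-\tfrac13\bigr)+\sum_{k\ge2}v_kB(r-k).
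$$
Put $m_k=\int\Lambda(t)\log|k+t|\,dt$. Two integrations by parts show that, for every $k\ge1$, the coefficient of $v_k$ in $\int_0^\infty V(r)r^{-2}dr$ is $-\Delta m_k$.

Next insert \eqref{eq:pk} in $\sum\gamma_kp_k$ and sum by parts. The boundary terms vanish at infinity, since $v_k=O(k^2)$, $v_{k+1}-v_k=O(k)$, $\gamma_k=O(k^{-2})$ and $\gamma_{k+1}-\gamma_k=O(k^{-3})$. The coefficient of $v_k$ is $-\frac12\Delta\gamma_k$ for $k\ge2$, and that of $v_1$ is $\sum_j\gamma_j+\gamma_1-\frac12\gamma_2$.

Expanding the logarithm gives $\gamma_k=2\log k-2m_k$. So the total coefficient of $v_k$ is $-\Delta\log k=a_k$ for $k\ge2$, and that of $v_1$ is $\sum_j\gamma_j-m_0-\log2$. Finally, $m_0=-\frac32$ and
$$
\sum_{k=1}^Km_k=\bigl(K+\tfrac12\bigr)\log K-K+\tfrac34+o(1).
$$
By Stirling's formula, $\sum_j\gamma_j=\log(2\pi)-\frac32$. Hence the coefficient of $v_1$ is $\log\pi=a_1$.
\end{proof}

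\section{Uniqueness of the minimizer}\label{sec:unique}

\subsection{Zero temperature.}
The \emph{Sturmian process} of density $\rho$ is $\eta_x=\lfloor\rho(x+1)+\theta\rfloor-\lfloor\rho x+\theta\rfloor$, with $\theta$ uniform on $[0,1]$. Such sequences are the classical ground states of lattice gases with convex repulsion \cite{Hu,PU}. In our setting this is visible from \eqref{eq:I}. We write $\{t\}$ for the fractional part of $t$.

\begin{lem}\label{lem:sturm}
The Sturmian process minimizes $e_\rho$, and it has $v_k=\{k\rho\}(1-\{k\rho\})$. For irrational $\rho$ it is the only minimizer.
\end{lem}

\begin{proof}
If the energy is finite, then $N_k$ is an integer-valued variable with mean $k\rho$. Hence $v_k\ge\{k\rho\}(1-\{k\rho\})$, with equality if and only if $|N_k-k\rho|<1$ almost surely. The Sturmian process has this property for all $k$.

Conversely, under any minimizer $|S(x)-S(x')|<1$ for all integers $x,x'$. Let $\theta=\sup_{x\in\Z}S(x)$. The shift changes $\theta$ by $\rho$ modulo $1$, so for irrational $\rho$ the variable $\theta$ is uniform modulo $1$. The integer $S(x)+\rho x$ lies in $[\rho x+\theta-1,\rho x+\theta]$, and therefore equals $\lfloor\rho x+\theta\rfloor$ almost surely.
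\end{proof}

This proves Theorem~\ref{mth:local}(a) for $\beta=\infty$. In the rest of this section $T>0$, and $\rho$ is as in Theorem~\ref{mth:local}(a). It suffices to show that there is only one ergodic minimizer. We suppose that $\mu^0\ne\mu^1$ are two ergodic minimizers and derive a contradiction.

\subsection{Two minimizers interlace.}
Let $g^i=\mu^i(\eta_0=1\mid\eta_{<0})$, a function of the past. Thus $s(\mu^i)=\E_{\mu^i}[\mathsf b(g^i)]$.

\begin{lem}\label{lem:coupling}
There is an ergodic stationary process $\Xi=(\eta^0_x,\eta^1_x,U_x)_{x\in\Z}$ with the following properties. The process $\eta^i$ has law $\mu^i$. The variable $U_x$ is uniform on $[0,1]$ and independent of the $\sigma$-field $\cA_x$ generated by $(\Xi_{x'})_{x'<x}$. Almost surely,
\begin{equation}\label{eq:causal}
\eta^i_x=\mathbf 1\{U_x<g^i(\tau^x\eta^i)\}\qquad(i=0,1).
\end{equation}
\end{lem}

\begin{proof}
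Sample the two pasts $\eta^i_{<0}$ from $\mu^i$, take independent uniform variables $U_x$, and define $\eta_x^i$ for $x\ge0$ by \eqref{eq:causal}. Then $\eta^i$ has law $\mu^i$. A weak limit point of the Ces\`aro averages of the shifts of this process is stationary, and in it $U_x$ is still uniform and independent of the past. The relation \eqref{eq:causal} also survives. Indeed, it is a property of the law of $((\tau^x\eta^i)_{\le0},U_x)$, and this law is the same for all $x\ge0$.

Invariant events belong to $\cA_0$ up to null sets, and the $\mu^i$ are ergodic. So almost every ergodic component has all the required properties.
\end{proof}

\begin{lem}\label{lem:interlace}
There is a process $D_x\in\{0,1\}$, a shift-equivariant function of $\Xi$, such that $D_x$ is $\cA_x$-measurable and $D_{x+1}-D_x=\eta^0_x-\eta^1_x$.
\end{lem}

\begin{proof}
Let $\omega_0$ be a fair bit independent of $\Xi$, and let $\omega_{x+1}\equiv\omega_x+\eta_x^0+\eta_x^1\pmod2$ for $x\in\Z$. Define two stationary processes $\zeta^0,\zeta^1$ by
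$$
\zeta_x^{\omega_x}=\max(\eta^0_x,\eta^1_x),\qquad\zeta_x^{1-\omega_x}=\min(\eta^0_x,\eta^1_x).
$$
Their paths are the two roundings of the midpoint of the paths of $\eta^0$ and $\eta^1$.

The pasts $\zeta^i_{<0}$ are determined by $\cA_0$ and $\omega_0$. Given these data, \eqref{eq:causal} shows that $\zeta_0^0$ and $\zeta_0^1$ are Bernoulli variables with parameters $g^0(\eta^0)$ and $g^1(\eta^1)$, in some order. Conditioning reduces entropy, so
$$
s(\zeta^0)+s(\zeta^1)\ge s(\mu^0)+s(\mu^1).
$$

Let $A_k=N_k(\eta^0)-N_k(\eta^1)$ and $A_k'=N_k(\zeta^0)-N_k(\zeta^1)$. Since $\zeta^0+\zeta^1=\eta^0+\eta^1$, the parallelogram identity gives
$$
v_k(\mu^0)+v_k(\mu^1)-v_k(\zeta^0)-v_k(\zeta^1)=\tfrac12\E[A_k^2-A_k'^2].
$$
The nonzero values of $\zeta^0-\zeta^1$ alternate in sign, so $|A'_k|\le1$. Also $A_k'\equiv A_k\pmod2$. Hence $A_k^2\ge A_k'^2$, with strict inequality when $|A_k|\ge2$. As $\mu^0$ and $\mu^1$ are minimizers and $a_k>0$, we conclude that $|A_k|\le1$ almost surely for all $k$.

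Thus the nonzero values of $\eta^0-\eta^1$ alternate in sign. By ergodicity and $\mu^0\ne\mu^1$, they occur infinitely often in both directions. Put $D_x=1$ if the last nonzero value before $x$ is $+1$, and $D_x=0$ otherwise.
\end{proof}

\subsection{Switching between the minimizers.}
For integers $j\ge1$ and $m$, put
$$
\hat\eta_x=\eta^1_{x-j},\qquad D'_x=D_x+\eta^1_{x-j}+\dots+\eta^1_{x-1}-m .
$$
The process $D'$ is bounded, integer-valued and ergodic. Moreover $D'_x$ is $\cA_x$-measurable, and $D'_{x+1}-D'_x=\eta^0_x-\hat\eta_x$. Its mean is $\vartheta=\E[D_0]+j\rho-m$. If $\rho$ is irrational, we can make $|\vartheta|$ arbitrarily small. If $\rho=p/q$, we can achieve $|\vartheta|\le\frac1{2q}$. In both cases we fix $j$ and $m$ so that
\begin{equation}\label{eq:theta}
\vartheta^2<\min(1,2T).
\end{equation}
Then $z:=\PP(D'_0=0)>0$, since otherwise $D'$ would be everywhere $\ge1$ or everywhere $\le-1$.

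Mark each site independently with a small probability $\eps$, and let $\sigma_0$ be a fair bit. The marks, $\sigma_0$ and $\Xi$ are independent. Define $\sigma\in X$ by requiring that $\sigma_x\ne\sigma_{x-1}$ if and only if $x$ is marked and $D'_x=0$. Such an $x$ is called a \emph{switch}. Each $\sigma_x$ is a fair bit independent of $\Xi$ and the marks, and all these processes are jointly stationary. Finally, let
$$
\xi_x=\eta^0_x\ \text{ if }\sigma_x=0,\qquad\xi_x=\hat\eta_x\ \text{ if }\sigma_x=1 .
$$
In the next two lemmas $\eps\to0$, while $\Xi$, $j$ and $m$ are fixed.

\begin{lem}\label{lem:cost}
We have $e_\rho(\xi)=\frac12\bigl(e_\rho(\mu^0)+e_\rho(\mu^1)\bigr)+\bigl(\frac12z\vartheta^2+o(1)\bigr)\,\eps\log\frac1\eps$.
\end{lem}

\begin{proof}
Since $D'$ vanishes at every switch,
$$
N_k(\xi)=\tfrac12\bigl(N_k(\eta^0)+N_k(\hat\eta)\bigr)+\tfrac12\bigl((-1)^{\sigma_k}D'_k-(-1)^{\sigma_0}D'_0\bigr).
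$$
The second term is centered given $\Xi$, and $D'_k-D'_0=N_k(\eta^0)-N_k(\hat\eta)$. It follows that
$$
v_k(\xi)=\tfrac12\bigl(v_k(\mu^0)+v_k(\mu^1)\bigr)+\E\bigl[D'_0D'_k\,\mathbf 1\{\sigma_0\ne\sigma_k\}\bigr].
$$
The last term is bounded, so the indices $k>1/\eps$ contribute $O(\eps)$ to the excess energy. Let $Z_k$ be the number of zeros of $D'$ in $\{1,\dots,k\}$. Then
$$
\PP(\sigma_0\ne\sigma_k\mid\Xi)=\tfrac12\bigl(1-(1-2\eps)^{Z_k}\bigr)=\eps Z_k+O(\eps^2k^2),
$$
and $Z_k/k\to z$ in $L^1$ by the ergodic theorem. Hence the excess energy is
$$
\frac\eps2\sum_{k\le1/\eps}ka_k\bigl(z\,\E[D_0'D_k']+o(1)\bigr)+O(\eps),
$$
where $o(1)$ refers to $k\to\infty$. Now $ka_k=\frac1k+O(k^{-3})$, and the Ces\`aro means of $\E[D_0'D_k']$ tend to $\vartheta^2$ by ergodicity. Summation by parts gives the result.
\end{proof}

\begin{lem}\label{lem:gain}
We have $s(\xi)\ge\frac12\bigl(s(\mu^0)+s(\mu^1)\bigr)+(z-o(1))\,\eps\log\frac1\eps$.
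\end{lem}

\begin{proof}
\emph{The entropy of the pair.} By the chain rule,
$$
s(\xi,\sigma)=\Ent(\sigma_0\mid\xi_{<0},\sigma_{<0})+\Ent(\xi_0\mid\xi_{<0},\sigma_{\le0}).
$$
In the first term, condition further on $\Xi$ and on the marks at negative sites. This bounds it below by $z\,\mathsf b(\eps)$.

In the second term, condition further on all the marks, which together with $\sigma_0$ are independent of $\Xi$. If $\sigma_0=0$, then $\xi_0=\eta^0_0$, and $(\xi_{<0},\sigma_{\le0})$ is determined by the marks and $\cA_0$. If $\sigma_0=1$ and no site of $(-j,0]$ is marked, then $\xi_0=\eta^1_{-j}$, and $(\xi_{<0},\sigma_{\le0})$ is determined by the marks and $\cA_{-j}$. By \eqref{eq:causal}, the second term is therefore at least $\frac12s(\mu^0)+\frac12(1-\eps)^js(\mu^1)$. Thus
\begin{equation}\label{eq:pair}
s(\xi,\sigma)\ge\tfrac12\bigl(s(\mu^0)+s(\mu^1)\bigr)+z\,\eps\log\tfrac1\eps-O(\eps).
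\end{equation}

\emph{Locating the switches.} It remains to prove that $s(\xi,\sigma)-s(\xi)=o(\eps\log\frac1\eps)$. Fix $\kappa\in(0,1)$ and let $\ell=\lfloor\kappa/\eps\rfloor$. By subadditivity,
$$
s(\xi,\sigma)-s(\xi)\le\tfrac1\ell\Ent\bigl(\sigma_{[0,\ell)}\mid\xi_{[0,\ell)}\bigr).
$$
Since $\mu^0\ne\mu^1$, there is a function $F$ of finitely many coordinates with mean $-1$ under $\mu^0$ and mean $1$ under $\mu^1$. Let $b$ be a large integer. Call a site $t$ \emph{good} if, for all $k\ge b$ and for both intervals $[t-k,t)$ and $[t,t+k)$, the average of $F(\tau^x\eta^0)$ over the interval is at most $-\frac12$ and that of $F(\tau^x\hat\eta)$ is at least $\frac12$. By the ergodic theorem, the probability $\delta_b$ that a given site is not good tends to $0$ as $b\to\infty$.

Let $M$ be the number of switches in $(0,\ell)$. Since $\E[M]\le1$, revealing $\sigma_0$, $M$, and whether all these switches are good costs entropy $O(1)$. We bound the remaining entropy in three cases.

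If $M\ge2$, there are at most $\ell^M$ possible sets of switches. This case contributes at most $\E[M(M-1)]\log\ell\le\kappa^2\log\ell$.

The event that $M=1$ and the switch is not good has probability at most $\kappa\delta_b$, because the marks are independent of $\Xi$. It contributes at most $\kappa\delta_b\log\ell$.

Suppose finally that there is a single switch $t$ and that it is good. Extend $\xi_{[0,\ell)}$ by zeros to $\xi'\in X$, and put $\Sigma(r)=\sum_{0\le x<r}F(\tau^x\xi')$ for $0\le r\le\ell$. If $\sigma_0=0$ and $|r-t|\ge b$, then $\Sigma(r)-\Sigma(t)\ge\frac b2-C_F$. Here the constant $C_F$ depends only on $F$ and accounts for the terms near $t$, $0$ and $\ell$. For $b>2C_F$, the switch thus lies within distance $b$ of the first minimum of $\Sigma$. If $\sigma_0=1$, the same holds with the first maximum. This case contributes at most $\log(2b)$.

Altogether,
$$
\limsup_{\eps\to0}\frac{s(\xi,\sigma)-s(\xi)}{\eps\log(1/\eps)}\le\kappa+\delta_b .
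$$
Let $b\to\infty$ and $\kappa\to0$, and use \eqref{eq:pair}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mth:local}\textup{(a)} for $\beta<\infty$]
By Lemmas~\ref{lem:cost} and~\ref{lem:gain},
$$
I_{\beta,\rho}(\xi)\le\Phi(\rho)+\Bigl(z\bigl(\tfrac12\vartheta^2-T\bigr)+o(1)\Bigr)\,\eps\log\tfrac1\eps .
$$
By \eqref{eq:theta}, this is less than $\Phi(\rho)$ for small $\eps$, a contradiction.
\end{proof}

\section{From partitions to stationary processes}\label{sec:global}
For a probability measure $Q$ on the partitions of $n$, put
$$
\cF(Q)=\E_Q[\cH]-T\Ent(Q),\qquad\cF_n=\min_Q\cF(Q).
$$
The minimum is attained at $\PP_n^{(\beta)}$. It equals $-T\log\sum_\la e^{-\beta\cH(\la)}$ for $\beta<\infty$, and $\min_\la\cH(\la)$ for $\beta=\infty$.

\subsection{The lower bound.}
Consider the measure
$$
\Gamma_Q=\E_Q\Bigl[\frac1L\sum_{|x|\le2L}\delta_{(x/L,\,\tau^x\eta)}\Bigr]
$$
on the compact space $[-2,2]\times X$. Replacing $\tau^x\eta$ by $\tau^{x+1}\eta$ changes the integral of a continuous function by $o(1)$. Hence every limit point of such measures as $n\to\infty$ has the form $du\,\nu_u(d\eta)$, with $\nu_u\in\cM$ for almost every $u$.

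\begin{prop}\label{prop:lower}
Suppose that, along a sequence of values of $n$, we have $\E_{Q_n}[\cH]=O(L)$ and $\Gamma_{Q_n}\to du\,\nu_u$. Then
$$
\liminf\frac{\E_{Q_n}[\cH]}L\ge\int_{-2}^2e_{\varrho(u)}(\nu_u)\,du,\qquad\limsup\frac{\Ent(Q_n)}L\le\int_{-2}^2s(\nu_u)\,du .
$$
Moreover, the expected numbers of particles to the right of $2L$ and of holes to the left of $-2L$ are $o(L)$.
\end{prop}

\begin{proof}
\emph{The energy.} All the terms of \eqref{eq:H} are nonnegative. Fix $K$. Keep only the pairs $\{t,t+r\}$ with $0<r\le K$ and $t\in[x,x+1)$, and the hooks $(x,x+k)$ with $k\le K$, where $|x|\le2L$. By the uniform continuity of $\varrho$,
$$
\frac{\phi(t+r)-\phi(t)}r=\frac1r\int_t^{t+r}\bigl(\eta_{\lfloor t'\rfloor}-\varrho(x/L)\bigr)\,dt'+o(1)
$$
uniformly. So the part of $\E_{Q_n}[\cH]/L$ that we keep is, up to $o(1)$, the integral of a fixed continuous function against $\Gamma_{Q_n}$. Its limit is the integral over $u$ of $\frac12\int_0^KV(r)r^{-2}dr+\frac12\sum_{k\le K}\gamma_kp_k$, computed for $\nu_u$ and $\rho=\varrho(u)$. Let $K\to\infty$ and apply Lemma~\ref{lem:energy}.

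\emph{The tails.} Let $x_0=\lfloor2L\rfloor$, $q_j=Q_n(\eta_{x_0+j}=1)$ and $m=\sum_{j\ge1}jq_j=\E_{Q_n}\bigl[\sum_{x>x_0}|y(x)|\bigr]$. The function $|y|$ is non-increasing. Its value at $0$ is the side of the Durfee square, which is at most $L$. Also $y=\phi$ on $[2L,\infty)$. Splitting the sum at $(2+\eps)L$ and using the last term of \eqref{eq:H}, we get
$$
m\le(\eps L+1)L+\frac{\E_{Q_n}[\cH]}{\arccosh(1+\eps/2)}
$$
for every $\eps>0$. Hence $m=o(L^2)$.

Any $k$ distinct positive integers have sum at least $k^2/2$, so $\sum_jq_j\le\sqrt{2m}=o(L)$. Next, $\mathsf b(q_j)\le\alpha jq_j+e^{-\alpha j}$ for every $\alpha>0$. Summing over $j$ and optimizing in $\alpha$ gives $\Ent(\eta_{>x_0})\le2\sqrt m=o(L)$. The left tail is treated in the same way, by conjugating $\la$.

\emph{The bulk.} For fixed $k$, the chain rule now gives
$$
\Ent(Q_n)\le\sum_{|x|\le2L}\Ent(\eta_x\mid\eta_{x-k},\dots,\eta_{x-1})+o(L).
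$$
Each summand is a concave continuous function of the law of $k+1$ consecutive letters. Therefore $\limsup\Ent(Q_n)/L\le4\Ent_{\bar\nu}(\eta_0\mid\eta_{-k},\dots,\eta_{-1})$, where $\bar\nu=\frac14\int\nu_u\,du$. As $k\to\infty$, this bound tends to $4s(\bar\nu)=\int s(\nu_u)\,du$.
\end{proof}

\subsection{The upper bound.}\label{ssec:upper}

\begin{prop}\label{prop:upper}
We have $\displaystyle\limsup_{n\to\infty}\cF_n/L\le\int_{-2}^2\Phi(\varrho(u))\,du$.
\end{prop}

\begin{proof}
We construct a random partition of $n$ by modifying the reference path $y^*$, defined by $y^*(x)=\lfloor R(x)\rfloor$ for $x\in\Z$.

\emph{Cutting into pieces.} Cut $[-\lceil2L\rceil,\lceil2L\rceil]$ into intervals $P$ with integer endpoints, and suppose that $y=y^*$ outside. Put
$$
\cH_P=\frac14\|\phi\|_P^2+\frac12\sum_{x<x'}\gamma_{x'-x}(1-\eta_x)\eta_{x'},\qquad
\mathcal B_P=\int_P\frac{1+\phi(t)^2}{1+\dist(t,\partial P)}\,dt,
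$$
where the sum runs over the steps of the path that lie in $P$. There is an absolute constant $C$ such that
\begin{equation}\label{eq:cut}
\cH\le\sum_P(\cH_P+C\mathcal B_P)+O(1).
\end{equation}
Indeed, $\phi$ vanishes outside the pieces, so the last term of \eqref{eq:H} is $O(1)$. For $t,t'$ not in the same piece, bound $(\phi(t)-\phi(t'))^2$ by $(t-t')^2$ if $|t-t'|\le1$, and by $2\phi(t)^2+2\phi(t')^2$ otherwise. For the hooks, use $\gamma_k=O(k^{-2})$ and note that each hook has an end in some piece.

We call $\cH_P+C\mathcal B_P$ the \emph{cost} of $P$. A bounded Lipschitz function $g$ satisfies $\|g\|_P^2=O(|P|)$. Hence a piece on which $y=y^*$ has cost $O(|P|)$, with an absolute constant.

\emph{A flat scale.} Fix $\rho\in(0,1)$ and a minimizer $\mu$ of $I_{\beta,\rho}$. Let $\bar v(\ell)=\max_{k\le\ell}v_k$. Averaging the inequality $v_k\le2v_j+2v_{j+k}$ over $\ell<j\le2\ell$ gives
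$$
\frac{\bar v(\ell)}\ell\le36\sum_{\ell<j\le3\ell}\frac{v_j}{j^2}.
$$
The energy of $\mu$ is finite, so $\sum_i3^{-i}\bar v(3^i)<\infty$. Thus $\bar v(\ell)\log\ell=o(\ell)$ along some sequence $\ell\to\infty$. Along this sequence, choose integers $w\ge1$ with
$$
\bar v(\ell)=o(w^2),\qquad w^2\log\ell=o(\ell).
$$

\emph{A block.} A block consists of a piece $P'$ of length $\ell$ followed by a piece $P''$ of length $C_\rho w$, where $C_\rho$ is a large integer. We place blocks only where $|R'-\rho|\le1/\ell$.

The path starts on $y^*$. Its steps in $P'$ are drawn from $\mu$ conditioned on the event $|S(\ell)|\le w$, which has probability $1-o(1)$. In $P''$ it takes steps $0$ while it is above $y^*$ and steps $1$ while it is below, and it follows $y^*$ once they meet. Since $0<\rho<1$, they meet within $P''$ if $C_\rho$ is large enough.

On $P'$, the function $\phi$ is a translate of $S$ plus a deterministic bounded function $g$ with $|g'|\le1/\ell$, so that $\|g\|_{P'}\le1$. The conditioning multiplies expectations of nonnegative variables by at most $1+o(1)$. Hence Lemma~\ref{lem:energy} and the triangle inequality give $\E[\cH_{P'}]\le\ell e_\rho(\mu)+o(\ell)$.

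Next, $\cH_{P''}=O(w^2)$ because $\phi$ is Lipschitz. Also $\E[\phi(t)^2]=O(w^2)$ throughout the block, so $\E[\mathcal B_{P'}+\mathcal B_{P''}]=O(w^2\log\ell)$. Both terms are $o(\ell)$. Finally, the entropy of the block is at least $\ell s(\mu)-o(\ell)$, since we conditioned on an event of probability $1-o(1)$.

Given $\delta>0$, we can therefore fix $\ell=\ell(\rho)$ so that
\begin{equation}\label{eq:block}
\E[\text{cost of the block}]-T\Ent(\text{block})\le(\Phi(\rho)+\delta)\,(|P'|+|P''|).
\end{equation}

\emph{Assembling the blocks.} Let $K=\{u:\delta\le|u|\le2-\delta\}$, let $u_0\in K$, and put $\rho=\varrho(u_0)$. By lower semicontinuity, $u_0$ has a neighborhood on which $|\varrho(u)-\rho|\le1/\ell(\rho)$ and $\Phi(\varrho(u))\ge\Phi(\rho)-\delta$. Split $K$ into finitely many intervals, each contained in one such neighborhood. Dilate them by $L$ and fill them with independent blocks of the corresponding type, leaving $O_\delta(1)$ sites uncovered. Use $y^*$ elsewhere. The resulting path has $|\phi|=O_\delta(1)$, so it describes a partition of size $n+O_\delta(L)$.

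\emph{Correcting the size.} Let $M=\lfloor L^{3/4}\rfloor$ and $\psi(t)=L^{1/3}\max(1-|t|/M,0)$. For $|\alpha|\le1$ and large $n$, the function $\lfloor R+\alpha\psi\rfloor$ is a lattice path on $[-M,M]$, because $R+\alpha\psi$ has slope close to $\frac12$ there. Substituting it for $y^*$ changes the size by $-\alpha\int\psi+O(M)$, and $\int\psi\sim L^{13/12}$. The sizes for $\alpha=-1$ and $\alpha=1$ thus lie on opposite sides of $n$.

Let $\alpha$ increase through a grid of mesh at most $L^{-1/3}$, and pass from each path to the next by removing one box at a time. One of the paths encountered has size exactly $n$, and it satisfies $\phi=\alpha\psi+O(1)$ on $[-M,M]$ for some $\alpha$. By scaling, $\|\psi\|_{\mathbb R}^2=O(L^{2/3})$. So the piece $[-M,M]$ has cost $O(L^{2/3}\log L+M)=o(L)$.

Let $Q$ be the law of the partition obtained. Its entropy is the sum of the entropies of the blocks. Since $\Phi$ is bounded, \eqref{eq:cut} and \eqref{eq:block} give
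$$
\cF(Q)\le L\int_{-2}^2\Phi(\varrho(u))\,du+O(\delta L)+o(L).
$$
Let $n\to\infty$ and then $\delta\to0$.
\end{proof}

\subsection{The laws of large numbers.}\label{ssec:lln}

\begin{proof}[Proof of Theorem~\ref{mth:local}\textup{(b)}, Theorem~\ref{mth:dim}\textup{(a)} and the convergence in Theorems~\ref{mth:d} and~\ref{mth:h}]
Let $A_n$, along some sequence of values of $n$, be events with $\log\PP_n^{(\beta)}(A_n)=o(L)$. Let $Q_n$ be $\PP_n^{(\beta)}$ conditioned on $A_n$. Then
$$
\cF(Q_n)=\cF_n-T\log\PP_n^{(\beta)}(A_n)=\cF_n+o(L).
$$
There are $e^{O(L)}$ partitions of $n$, so Proposition~\ref{prop:upper} gives $\E_{Q_n}[\cH]=O(L)$. Along any subsequence on which $\Gamma_{Q_n}\to du\,\nu_u$, Propositions~\ref{prop:lower} and~\ref{prop:upper} yield
$$
\int\Phi(\varrho(u))\,du\ge\limsup\frac{\cF(Q_n)}L\ge\liminf\frac{\cF(Q_n)}L\ge\int I_{\beta,\varrho(u)}(\nu_u)\,du\ge\int\Phi(\varrho(u))\,du .
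$$
So equality holds throughout, and $\nu_u$ minimizes $I_{\beta,\varrho(u)}$ for almost every $u$. The number $\varrho(u)$ is irrational for all but countably many $u$. By Theorem~\ref{mth:local}(a), we get $\nu_u=\mu_{\beta,\varrho(u)}$ almost everywhere. In particular this family is measurable, and $\Gamma_{Q_n}$ converges along the original sequence.

It follows that the $Q_n$-expectation of the statistic in Theorem~\ref{mth:local}(b) tends to the stated limit. By the tail estimate of Proposition~\ref{prop:lower},
$$
\E_{Q_n}[d_h]=\E_{Q_n}\Bigl[\sum_{|x|\le2L}(1-\eta_x)\eta_{x+h}\Bigr]+o(L),
$$
so $\E_{Q_n}[d_h]/L$ tends to the constant $c_h(\beta)$ of \eqref{eq:formulas}. Finally, write $\E_{Q_n}[\cH]=\cF(Q_n)+T\Ent(Q_n)$. The two inequalities of Proposition~\ref{prop:lower} then show that $\E_{Q_n}[\cH]/L$ tends to the constant $\mathfrak d(\beta)$ of \eqref{eq:formulas}.

Let $W_n$ be any of these three statistics, and let $W$ be its limit. Taking for $A_n$ the whole space gives $\E[W_n]\to W$. If one of the events $\{W_n>W+\eps\}$ and $\{W_n<W-\eps\}$ had probability $e^{-o(L)}$ along a subsequence, taking it as $A_n$ would contradict $\E_{Q_n}[W_n]\to W$. Hence the convergence is exponential. By Lemma~\ref{lem:VK}, the statement for $\cH/L$ is Theorem~\ref{mth:dim}(a).
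\end{proof}

The proof also gives the free energy: for $0<\beta<\infty$,
$$
\lim_{n\to\infty}\frac1{\sqrt n}\log\sum_{|\la|=n}\Bigl(\frac{f_\la}{\sqrt{n!}}\Bigr)^\beta=-\beta\int_{-2}^2\Phi(\varrho(u))\,du .
$$

\section{The constants}\label{sec:constants}
We now complete the proofs of Theorems~\ref{mth:d}--\ref{mth:dim}. In the integrals \eqref{eq:formulas} it is enough to consider irrational densities, so we assume that $\rho$ is irrational.

\subsection{Partitions of maximal dimension.}\label{ssec:infty}
Let $g(r)=\{kr\}(1-\{kr\})$. On $(0,1)$ we have $g''=-2k^2+2k\sum_{j=1}^{k-1}\delta_{j/k}$, and $\sum_{j=1}^{k-1}\sin\frac{\pi j}k=\cot\frac\pi{2k}$. The substitution $u=2\cos\pi r$ and two integrations by parts give
\begin{equation}\label{eq:J}
J_k:=\int_{-2}^2g(\varrho(u))\,du=2\pi\int_0^1g(r)\sin\pi r\,dr=\frac{8k^2}{\pi^2}-\frac4\pi\,t_k .
\end{equation}
This also holds for $k=0$. By Lemma~\ref{lem:sturm} and \eqref{eq:formulas}, we have $\mathfrak d(\infty)=\frac12\sum_ka_kJ_k$, which is Theorem~\ref{mth:dim}(b). For the numerical value, note that $J_k=\frac23+O(k^{-2})$ and $\sum_{k\ge2}a_k=\log2$, so that
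$$
\mathfrak d=\frac{4\log\pi}{\pi^2}+\frac{\log2}3+\frac12\sum_{k\ge2}a_k\Bigl(J_k-\frac23\Bigr)=0.463941\ldots+0.231049\ldots+0.00535\ldots
$$
Similarly, \eqref{eq:pk} gives $c_h(\infty)=J_1-\frac12\Delta J_h=\frac2\pi\Delta t_h$. In particular $c(\infty)=\frac4\pi$, since $t_1=0$ and $t_2=2$.

\subsection{Continuity and the limit $\beta\to0^+$.}
Since $0\le s\le\log2$, replacing $T$ by $T'$ changes $I_{\beta,\rho}$ by at most $|T-T'|\log2$. By lower semicontinuity, every limit point of $\mu_{\beta',\rho}$ as $\beta'\to\beta\in(0,\infty]$ minimizes $I_{\beta,\rho}$. It is therefore equal to $\mu_{\beta,\rho}$. Dominated convergence in \eqref{eq:formulas} shows that $c_h$ is continuous on $(0,\infty]$.

To treat $\beta\to0^+$, cut the Sturmian process into intervals of length $\ell$, with an independent uniform offset. Permute the letters of each interval uniformly and independently. The resulting measure $\nu_\ell\in\cM$ satisfies $|N_k-k\rho|\le2\ell+1$, so its energy is finite. Moreover,
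$$
s(\nu_\ell)\ge\frac1\ell\min_{|m-\ell\rho|<1}\log\binom\ell m\longrightarrow\mathsf b(\rho)\qquad(\ell\to\infty).
$$
By minimality, $s(\mu_{\beta,\rho})\ge s(\nu_\ell)-\beta e_\rho(\nu_\ell)$. Thus every limit point of $\mu_{\beta,\rho}$ as $\beta\to0^+$ has density $\rho$ and entropy at least $\mathsf b(\rho)$, and so it is the product measure. Hence
$$
\lim_{\beta\to0^+}c_h(\beta)=\int_{-2}^2\varrho(u)(1-\varrho(u))\,du=J_1=\frac8{\pi^2}.
$$
This completes the proof of Theorem~\ref{mth:h}. In Theorem~\ref{mth:d}, only \eqref{eq:ineq} remains.

\subsection{The inequalities.}

\begin{lem}\label{lem:neg}
For $0<\beta<\infty$,
$$
\rho(1-\rho)\le\mu_{\beta,\rho}(\eta_0=0,\eta_1=1)\le\min(\rho,1-\rho).
$$
\end{lem}

\begin{proof}
The upper bound holds for every stationary process of density $\rho$. For the lower bound, let $I^K=\frac12\sum_{k\le K}a_kv_k-Ts$. This is the free energy of a one-dimensional interaction of finite range. By the transfer matrix method \cite{Ge}, it has a unique minimizer $\mu^K$, which is the limit as $M\to\infty$ of the Gibbs measures on $[-M,M]$ with free boundary conditions.

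In terms of the lattice path normalized by $y(0)=0$, these Gibbs measures have weights
$$
\exp\Bigl(-\frac\beta2\sum_{0<x'-x\le K}a_{x'-x}\bigl(y(x')-y(x)-\rho(x'-x)\bigr)^2\Bigr).
$$
The paths form a distributive lattice under pointwise maximum and minimum, and the weights are log-supermodular. By the FKG inequality \cite{FKG}, the increasing functions $y(1)=\eta_0$ and $y(-1)=-\eta_{-1}$ are nonnegatively correlated. Hence two adjacent letters are nonpositively correlated under $\mu^K$.

For $K_0\le K$ we have $I^{K_0}(\mu^K)\le I^K(\mu^K)\le\Phi(\rho)$. Let $K\to\infty$ and then $K_0\to\infty$. This shows that every limit point of $\mu^K$ minimizes $I_{\beta,\rho}$. So $\mu^K\to\mu_{\beta,\rho}$, and the correlation inequality passes to the limit.
\end{proof}

The Sturmian process attains the upper bound of Lemma~\ref{lem:neg}. Integration over $u$ therefore gives $\frac8{\pi^2}\le c(\beta)\le c(\infty)=\frac4\pi$.

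It remains to compare $c(\beta)$ with $1$. Let $\beta<\infty$, $\mathcal Z_n=\sum_{|\la|=n}(f_\la)^\beta$ and $F_n=\E[d(\la_{(n)}^{(\beta)})]$. Write $\nu\nearrow\la$ if $|\la|=n$ and $\nu$ is obtained from $\la$ by removing a box. Every term of
$$
\sum_{\nu\nearrow\la}\bigl(f_\la-\sqrt nf_\nu\bigr)\bigl(f_\la^{\beta-1}-(\sqrt nf_\nu)^{\beta-1}\bigr)
$$
is nonnegative if $\beta\ge1$ and nonpositive if $\beta\le1$. A partition $\la$ has $d(\la)$ removable boxes, and $\nu$ has $d(\nu)+1$ addable boxes. With the branching rules $\sum_\nu f_\nu=f_\la$ and $\sum_\la f_\la=nf_\nu$, the sum equals
$$
\mathcal Z_n\,(F_n-\sqrt n)+n^{\beta/2}\mathcal Z_{n-1}\,(F_{n-1}+1-\sqrt n).
$$
After division by $\sqrt n\,(\mathcal Z_n+n^{\beta/2}\mathcal Z_{n-1})$, this is a convex combination of two quantities that both tend to $c(\beta)-1$. Hence $c(\beta)\ge1$ for $\beta\ge1$, and $c(\beta)\le1$ for $\beta\le1$. This proves \eqref{eq:ineq} and completes the proof of Theorem~\ref{mth:d}.\qed

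\section{Discussion and future work}\label{sec:discussion}

\subsection{Monotonicity.}
Of the two conjectures of \cite{HX}, what remains open is the monotonicity of $c$ within each of the intervals $(0,1)$ and $(1,\infty)$. By \eqref{eq:pk} and \eqref{eq:formulas}, it would follow if $v_2(\mu_{\beta,\rho})$ were non-increasing in $\beta$. The variational principle gives this only for the weighted sum $\sum_ka_kv_k$. A proof must use something specific to hook length $1$, because $c_2$ is not monotone. Indeed, Theorem~\ref{mth:h} and Bufetov's value at $\beta=2$ give
$$
c_2(0^+)=\frac8{\pi^2}\approx0.811,\qquad c_2(2)=\frac{128}{15\pi^2}\approx0.865,\qquad c_2(\infty)=\frac2\pi\bigl(3\sqrt3-4\bigr)\approx0.761 .
$$

\subsection{Lower-order terms.}
Our method gives no rate of convergence. At $\beta=2$, the expansions of \cite{HX} remain much more precise for the expectation. It would be interesting to find the second term of $\E[d(\la_{(n)}^{(\beta)})]$ for general $\beta$. We also do not know whether Theorem~\ref{mth:local}(a) holds for $\rho=p/q$ when $8q^2\le\beta<\infty$. For each $\beta$ this concerns finitely many densities, which do not affect the laws of large numbers.

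\end{document}
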